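\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bbeta}{\boldsymbol{\beta}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\dv}{\operatorname{div}}

\title[Localized perturbations of Friedmann universes]{Future stability and structure of singularities for localized perturbations of flat Friedmann universes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study small, compactly supported, spherically symmetric perturbations of the flat Friedmann solutions on $\R^3$ of the Einstein--Euler system with $p=K\rho$, $0<K<1$, and no cosmological constant. The radiation fluid $K=1/3$ is the threshold between stability and shock formation. For $K<1/3$ the perturbed spacetime is smooth, future geodesically complete, and converges to the Friedmann solution. For $K\ge1/3$, all sufficiently small positive multiples of any nonzero perturbation form a shock, and we find the sharp asymptotics of the lifespan. Under a nondegeneracy condition, the first singularity is a $C^{1/3}$ cusp on a single sphere, described by the stable self-similar Burgers profile.

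\noindent{\it Keywords}: Einstein--Euler system; Friedmann solution; Future stability; Shock formation
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Einstein--Euler system with a linear pressure law:
\begin{equation}\label{EE}
G_{ab}=(\rho+p)u_au_b+pg_{ab},\qquad p=K\rho,\qquad 0<K<1 .
\end{equation}
Here $G$ is the Einstein tensor of the metric $g$, $\rho>0$ is the energy density, and $u$ is the unit four-velocity. The flat Friedmann solution on $(0,\infty)\times\R^3$ is
\begin{equation}\label{FLRW}
\bar g=t^{2\alpha}\big(-K^{-1}dt^2+|dx|^2\big),\quad \bar\rho=3K\alpha^2t^{-2-2\alpha},\quad \alpha=\frac{2}{1+3K}\in\Big(\frac12,2\Big).
\end{equation}
The conformal time $t$ is normalized so that sound travels at unit speed. The expansion is decelerated. The case $K=1/3$, that is $\alpha=1$, is the standard model of the radiation era.

With a positive cosmological constant and $0<K<1/3$, the Friedmann solutions are future stable \cite{RoS,Sp12}. Much less is known for \eqref{FLRW}. Rendall and St\aa hl \cite{RS} proved breakdown for plane symmetric solutions with large gradients. On fixed expanding backgrounds, Speck \cite{Sp13} proved small-data shock formation for the radiation fluid, and periodic fluids on decelerated backgrounds are studied in \cite{FMOOW,OO}. For the coupled system on the torus, Marshall's simulations \cite{Ma} show shocks for every $K$, whereas Bernhardt, Fajman and Wyatt \cite{BFW} proved stability for certain polytropic pressure laws. On $\R^3$ waves also disperse. Taylor \cite{Ta} used this to prove spherically symmetric stability for massless Vlasov matter. The effect of dispersion on fluids is raised as a question at the end of \cite{FMOOW}.

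We answer this question for the coupled system \eqref{EE} in spherical symmetry, for all $0<K<1$. To our knowledge, neither the nonlinear stability of \eqref{FLRW} for some such $K$, nor shock formation from small localized perturbations of it, was known before.

Our description of the cusp is modeled on the work of Bae, Kim and Kwon \cite{BKK} on the Euler--Poisson system of ion dynamics, which builds on \cite{BSV}. They treat that system as a perturbed Burgers equation. The field is smoother than the fluid and is bounded through a conserved energy. One Riemann function stays Lipschitz because its characteristics cross the steep region transversally. The other approaches a self-similar Burgers profile. We write \eqref{EE} as a system of Euler--Poisson type, whose Riemann functions behave similarly.

Our setting differs in two ways. First, gravity is attractive, so its energy has the wrong sign. We use instead the energy associated with the scale invariance of \eqref{FLRW}, which turns out to be coercive for $K>0$. Second, our data are small and the shock forms very late, so we work in characteristic variables and extract the profile at the end. Here we draw on the small-data theory of John, H\"ormander and Christodoulou \cite{Jo,Ho,Ch}. The interior decay estimate is a version of that of Klainerman and Sideris \cite{KS}.

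\subsection{Riemann functions}
Write $x=r\omega$ with $|\omega|=1$, and put
\[
y=r/t,\qquad \mu=\alpha(\alpha+1)<6 .
\]
Bold letters denote radial vector fields, for example $\bv=v\omega$ and $\by=x/t$. Following \cite{MS,LL}, we use time slices orthogonal to the fluid, and the area radius $t^\alpha r$:
\begin{equation}\label{metric}
\begin{gathered}
g=t^{2\alpha}\big(-K^{-1}n^2dt^2+\Gamma^{-2}(dr-\beta\,dt)^2+r^2d\omega^2\big),\\
u=\sqrt K\,t^{-\alpha}n^{-1}D,\qquad D=\partial_t+\beta\partial_r .
\end{gathered}
\end{equation}
We introduce $\delta,\ell,v,b$ by
\begin{equation}\label{vars}
\begin{gathered}
\rho/\bar\rho=1+(1+K)\delta=e^{(1+K)\ell},\qquad n=e^{-K\ell},\\
\beta=nv+\alpha(n-1)y,\qquad \Gamma^2=1+K(v^2+2\alpha yv-2\mu yb).
\end{gathered}
\end{equation}
As shown in subsection~\ref{reduction}, \eqref{EE} becomes
\begin{subequations}\label{EP}
\begin{align}
&D\ell+n\dv\bv=3\alpha(1-n)/t,\label{EP1}\\
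&D\bv+n\Gamma^2\nabla\ell=-\big(\alpha n\bv+\mu n\bb+\mu(n-1+Kn\delta)\by\big)/t,\label{EP2}\\
&t\dv\bb=\delta .\label{EP3}
\end{align}
\end{subequations}
Thus $\bb$ plays the role of the electric field in \cite{BKK}. The single field $\bh=t^\alpha\bb$ determines the solution, since \eqref{EP3} and the integrated form of \eqref{EP1} read
\begin{equation}\label{hv}
\delta=t^{1-\alpha}\dv\bh,\qquad e^{\ell}(\bv+\alpha\by)=\alpha(1+\delta)\by-t^{1-\alpha}(\partial_t\bh-\bh/t).
\end{equation}

The sound speeds are $\lambda_\pm=\beta\pm n\Gamma$, and we put $D_\pm=\partial_t+\lambda_\pm\partial_r$. Near $y=1$ we define the Riemann functions
\begin{equation}\label{wz}
w=\frac{J+\ell}2,\qquad z=\frac{J-\ell}2,\qquad J=\int_0^v\frac{dv'}{\Gamma(v',y,b)} .
\end{equation}

\subsection{Radiation field and Burgers profile}
The linearized equation for $\bh$ is
\begin{equation}\label{lin}
\mathcal L\bh^0:=\partial_t^2\bh^0-\Delta\bh^0-\mu t^{-2}\bh^0=0 .
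\end{equation}
For a smooth radial solution with compactly supported data, set
\begin{equation}\label{Psi}
\Psi(q)=\lim_{t\to\infty}(rh^0)(t,t-q),\qquad \Upsilon=-\Psi'',\qquad \Upsilon_*=\max\Upsilon .
\end{equation}
By Lemma~\ref{linear} these are well defined, and $\Upsilon_*>0$ unless $\bh^0=0$.

The stable self-similar Burgers profile $\overline W(Y)$ is the real root of $Y+\overline W+\overline W^3=0$.

\subsection{Main results}
By scaling we may take the initial time to be $t=1$. Fix any $R_0>0$. The data $(\bh,\partial_t\bh)|_{t=1}$ are smooth radial vector fields supported in $\{r\le R_0\}$. Equivalently, we prescribe $\delta$ and $\bv$ supported in this ball, with $\int\delta\,dx=0$. The last condition is what makes the geometry agree with \eqref{FLRW} outside the ball. There are no further constraints. We write $\partial=(\partial_t,\nabla)$ and $\mathcal N=(\delta,\bv,\bbeta,n-1,\Gamma-1)$.

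\begin{theorem}\label{thm1}
Let $0<K<1/3$. There are $\ve_0,C>0$, depending only on $K$ and $R_0$, with the following property. If
\[
\ve:=\|\bh(1)\|_{H^5}+\|\partial_t\bh(1)\|_{H^4}\le\ve_0,
\]
then the solution of \eqref{EE} is smooth on $[1,\infty)\times\R^3$, equals \eqref{FLRW} for $r\ge t-1+R_0$, and satisfies
\[
|\mathcal N|+|\partial\mathcal N|\le C\ve t^{-\alpha}.
\]
The spacetime is future causally geodesically complete.
\end{theorem}

\begin{theorem}\label{thm2}
Let $1/3\le K<1$ and fix data $(\bh_0,\bh_1)\ne0$. Let $\Upsilon$ belong to the solution of \eqref{lin} with these data. For all small $\ve>0$, the solution of \eqref{EE} with data $\ve(\bh_0,\bh_1)$ is smooth on $[1,T_*)\times\R^3$, where the maximal time $T_*$ is finite. Moreover:
\begin{enumerate}[(i)]
\item As $\ve\to0$,
\[
\ve\log T_*\to\frac{3}{2\Upsilon_*}\ \text{ if }K=\frac13,\qquad
\ve T_*^{1-\alpha}\to\frac{1-\alpha}{(1-K)\Upsilon_*}\ \text{ if }K>\frac13 .
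\]
\item We have $|\mathcal N|\le C\ve t^{-\alpha}$ for $t<T_*$. There is an outgoing sound ray $r=r_*(t)$, which is a timelike curve of finite length, along which $\nabla_au^a\to-\infty$ as $t\nearrow T_*$.
\item Suppose that $\Upsilon$ attains its maximum at exactly one point, and that $\Upsilon''<0$ there. Then $\nabla(\delta,\bv)$ blows up only on the sphere $r=r_*(T_*)$. The $C^{1/3}$ norms of $\delta$ and $\bv$ stay bounded, and for $1/3<\nu\le1$,
\[
[\delta(t)]_{C^\nu}\sim[\bv(t)]_{C^\nu}\sim(T_*-t)^{-(3\nu-1)/2}\qquad\text{as }t\nearrow T_* .
\]
There are constants $c_1,c_2>0$ such that, locally uniformly in $Y$,
\[
\frac{w\big(t,r_*(t)+c_1(T_*-t)^{3/2}Y\big)-w(t,r_*(t))}{c_2(T_*-t)^{1/2}}\longrightarrow\overline W(Y).
\]
\end{enumerate}
\end{theorem}

The constants in (iii) may depend on $\ve$. The hypothesis of (iii) holds on a nonempty open set of data (subsection~\ref{nondeg}). Since $\nabla_au^a$ is a scalar, the singularity in (ii) is not a coordinate effect. We make no claim about perturbations without spherical symmetry, or about times after $T_*$.

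Outline of the paper: Section~\ref{sec2} states two bootstrap propositions and deduces both theorems from them. The propositions are proved in Sections~\ref{sec3} and~\ref{sec4}. Section~\ref{app} contains the reduction of \eqref{EE} and the linear theory.

\section{Stability estimates}\label{sec2}

\subsection{The wave equation and characteristic variables}
Put
\[
V[\bff]=(\bff/t,\partial_t\bff,\nabla\bff),\qquad V=V[\bh],\qquad \U=t^{1-\alpha}V .
\]
By \eqref{vars} and \eqref{hv}, $\mathcal N$ is a smooth function of $(\by,\U)$ that vanishes at $\U=0$. Equation \eqref{EP2} is the quasilinear wave equation
\begin{equation}\label{wave}
\mathcal P\bh:=\partial_t^2\bh+A^k\partial_k\partial_t\bh-\gamma\Delta\bh=\mu t^{-2}\bh+t^{-1}QV ;
\end{equation}
see subsection~\ref{reduction}. Here $\gamma=-\lambda_+\lambda_-$, and $A^k$ is the symmetric matrix defined by
\[
A^k\bff\cdot\bff=2f_k\,\bbeta\cdot\bff .
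\]
The coefficients $A^k$, $\gamma-1$ and $Q$ are smooth functions of $(\by,\U)$ that vanish at $\U=0$. The equation is equivariant under $O(3)$.

We use the standard local theory of symmetric quasilinear wave systems \cite{HKM,Ho}. Fix a small $c_*>0$. Small data give a unique smooth solution with $\|\U\|_{L^\infty}<c_*$ on a maximal interval $[1,T_*)$. It is radial by uniqueness, and it vanishes for
\[
q:=t-r\le q_0:=1-R_0 .
\]
If $T_*<\infty$, then $\|V\|_{H^4}$ is unbounded or $\limsup\|\U\|_{L^\infty}=c_*$. In the setting of Theorem~\ref{thm2}, $\ve^{-1}\bh\to\bh^0$ in $C^\infty$ on each bounded time interval as $\ve\to0$.

In that setting we describe the wave zone as follows. Given $\xi_1>q_0$ and a large time $t_1$, let $r=t-q(t,\xi)$ be the integral curve of $D_+$ with $q(t_1,\xi)=\xi\in[q_0,\xi_1]$. Regard all functions as functions of $(t,\xi)$, and put
\begin{equation}\label{scaled}
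\begin{gathered}
w=\ve t^{-\alpha}W,\qquad z=\ve t^{-\alpha-1}Z,\qquad b=\ve t^{-\alpha-1}B,\qquad M=\partial_\xi q,\\
L=tD_+,\qquad \tau=\ve\int_1^ts^{-\alpha}ds,\qquad \sigma=L\tau=\ve t^{1-\alpha}.
\end{gathered}
\end{equation}
Then $L$ is $t\partial_t$ at fixed $\xi$, and $\partial_r=-M^{-1}\partial_\xi$. We have $M>0$ for $t<T_*$.

\subsection{Bootstrap argument}
Let
\[
S=t\partial_t+x\cdot\nabla,\qquad \bar t=t+R_0,\qquad \Sigma(t)=1+\int_1^ts^{-\alpha}ds\ \ge\ t^{1-\alpha}.
\]
Let $r=\varrho(t)$ be an integral curve of $D_+$ with $t/2\le\varrho\le\bar t$, defined on an interval $[t_1,t_2)\subset[1,T_*)$. Define
\[
E(t)=\|V\|_{H^4(r<\varrho)}+\|SV\|_{H^3(r<\varrho)} .
\]
We assume that, for some $\Lambda\ge0$, the following bounds hold on $r=\varrho(t)$:
\begin{equation}\label{bdry}
\begin{gathered}
\bar t-\varrho+t|\varrho'-1|\le\Lambda,\\
t\big(|\bff|+|\partial\bff|\big)+t^2\big(|D_+\bff|+|\nabla^\perp\bff|+|(\partial_t\bff)^\perp|\big)\le\Lambda\ve .
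\end{gathered}
\end{equation}
Here $\bff$ is any of the fields $\partial_x^IS^j\bh$ with $j\le1$ and $|I|+j\le4$, and $\perp$ denotes the part orthogonal to $\omega$.

\begin{proposition}\label{prop1}
Let $0<K<1$ and assume \eqref{bdry}. There are $c_0,C>0$ depending only on $K,R_0$, and $C_\Lambda$ depending also on $\Lambda$, with the following property. Put $E_1=E(t_1)+C_\Lambda\ve t_1^{-1/2}$. As long as $E_1\Sigma(t)\le c_0$, we have
\[
E(t)\le CE_1,\qquad |\U|+|\partial\U|\le CE_1t^{-\alpha}\quad\text{for }r\le\varrho(t).
\]
If $\Lambda=0$, we may take $C_\Lambda=0$.
\end{proposition}

The next proposition controls the wave zone, however small $M$ becomes.

\begin{proposition}\label{prop2}
In the setting of Theorem~\ref{thm2}, fix $\xi_1>q_0$ and $\bar\tau>0$. There is a constant $C$ such that, for every large $t_1$ and all $\ve\le\ve_0(t_1)$, the following hold when $t_1\le t<T_*$, $\tau\le\bar\tau$ and $q_0\le\xi\le\xi_1$:
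\begin{subequations}
\begin{align}
&|L^k\partial_\xi^l(q,W,Z,B)|\le C\quad(k+l\le6),\qquad |\partial_rZ|+|\partial_rB|\le C,\label{p2a}\\
&|\partial_\xi^l(M-1+(1-K)\tau\Upsilon)|\le C/t_1\quad(l\le2),\label{p2b}\\
&|\partial_\xi W-\Upsilon|+|\sigma^{-1}LM+(1-K)\Upsilon|\le C/t_1 .\label{p2c}
\end{align}
\end{subequations}
Here $\Upsilon=\Upsilon(\xi)$.
\end{proposition}

\subsection{Global continuation and proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Take $t_1=1$ and $\varrho=\bar t$. The solution vanishes near this curve, so \eqref{bdry} holds with $\Lambda=0$. Equation \eqref{wave} gives $E(1)\le C\ve$. Since $\alpha>1$, the function $\Sigma$ is bounded. For small $\ve$, Proposition~\ref{prop1} therefore applies on all of $[1,T_*)$. It gives $T_*=\infty$ and the stated decay.

The coordinate speed of light is bounded, so $t\to\infty$ along every future inextendible causal geodesic. Let $X$ be its tangent vector, $\lambda$ the affine parameter, and $\mathsf e=-g(X,u)$. By \eqref{expansion} below, in the rest frame of the fluid $\nabla u$ is a positive multiple of $g+u\otimes u$ plus $O(\ve t^{-2\alpha})$. Hence
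\[
\frac{d\mathsf e}{d\lambda}=-X^aX^b\nabla_au_b\le C\ve t^{-2\alpha}\mathsf e^2,\qquad \frac{dt}{d\lambda}=\frac{\sqrt K\,\mathsf e}{t^\alpha n}.
\]
Thus $\frac d{dt}\log\mathsf e\le C\ve t^{-\alpha}$, and $\mathsf e$ is bounded above. It follows that $d\lambda/dt\ge ct^\alpha$, so the geodesic is future complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Put $\tau_*=1/((1-K)\Upsilon_*)$ and $\bar\tau=2\tau_*$. We choose $\xi_1$ large, then $t_1$ large, and then $\ve$ small. Throughout, $t_1\le t<T_*$ and $\tau\le\bar\tau$.

Step 1: The region behind the wave zone. By Lemma~\ref{linear}(c), we may assume that $|\Upsilon|\le\Upsilon_*/8$ on $[\xi_1,\infty)$. Then \eqref{p2b} gives $M(t,\xi_1)\ge1/2$. We verify \eqref{bdry} for $\varrho=t-q(t,\xi_1)$. Its first line follows from \eqref{p2a}, since $t(1-\varrho')=Lq$. For the second line, note that
\[
h=\ve B/t,\qquad \partial_r=-M^{-1}\partial_\xi,\qquad S=L+(Lq-q)\partial_r .
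\]
By \eqref{p2a}, $|L^k\partial_r^lS^jh|\le C\ve/t$ on this curve when $k+l+j\le5$. The field $\partial_x^IS^j\bh$ equals $\omega^I(\partial_r^{|I|}S^jh)\,\omega$ plus terms $c(\omega)r^{-k}\partial_r^{|I|-k}S^jh$ with $k\ge1$. Also $D_+=L/t$. Hence \eqref{bdry} holds, with $\Lambda$ independent of $t_1$ and $\ve$.

By Lemma~\ref{linear}(b) and the convergence $\ve^{-1}\bh\to\bh^0$, we have $E(t_1)\le C\ve\xi_1^{-1/2}$, with $C$ independent of $\xi_1$ and $t_1$. Since $\ve\Sigma\le1+\bar\tau$,
\[
E_1\Sigma\le(1+\bar\tau)\big(C\xi_1^{-1/2}+C_\Lambda t_1^{-1/2}\big)\le c_0
\]
by our order of choices. Proposition~\ref{prop1} now gives $E\le C\ve$, and $|\U|+|\partial\U|\le C\ve t^{-\alpha}$ for $r\le\varrho$. Together with \eqref{p2a}, this gives $|\U|\le C\ve t^{-\alpha}$ everywhere.

Step 2: The lifespan. Since $M>0$, estimate \eqref{p2b} at a maximum point of $\Upsilon$ gives $\tau\le\tau_*+C/t_1<\bar\tau$. Therefore $T_*<\infty$, and all our estimates hold up to $T_*$. By \eqref{p2a}, the functions $q,W,Z,B$ extend to $C^5$ functions on $[t_1,T_*]\times[q_0,\xi_1]$.

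If $M(T_*,\cdot)$ had no zero, then $\|V\|_{H^4}$ would be bounded, by Step 1 and \eqref{p2a}. This contradicts the continuation criterion. Hence $M(T_*,\xi_*)=0$ for some $\xi_*$. Now \eqref{p2b} yields
\begin{equation}\label{near}
|\tau(T_*)-\tau_*|+|\Upsilon(\xi_*)-\Upsilon_*|\le C/t_1 .
\end{equation}
As $t_1$ can be arbitrarily large, $\tau(T_*)\to\tau_*$ when $\ve\to0$. This is (i).

Step 3: Blow-up of the expansion. Let $r_*(t)=t-q(t,\xi_*)$. By \eqref{p2c} and \eqref{near}, $\partial_\xi W>0$ and $\partial_tM<0$ at $(T_*,\xi_*)$. Thus
\[
\partial_rw=-\ve t^{-\alpha}M^{-1}\partial_\xi W\to-\infty\qquad\text{along }r=r_*(t).
\]
The derivatives $\partial_rz$ and $\partial_rb$ are bounded by \eqref{p2a}. Since $J=w+z$, it follows that $\partial_rv\to-\infty$. By \eqref{expansion},
\[
\nabla_au^a=\sqrt K\,t^{-\alpha}(3\alpha/t+\dv\bv)\to-\infty .
\]
Finally, $g(D_+,D_+)=t^{2\alpha}n^2(1-K^{-1})$ is negative and bounded for $t<T_*$. This proves (ii).

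Step 4: The cusp. Assume the hypothesis of (iii). By \eqref{p2b} and \eqref{near}, $M(T_*,\cdot)\ge0$ is $C^2$-close to $1-\Upsilon/\Upsilon_*$. Hence $\xi_*$ is its only zero, and $\partial_\xi^2M(T_*,\xi_*)>0$. Together with Step 1, this identifies the singular set. Put $\vartheta=T_*-t$. There are $m_1,m_2>0$ such that
\begin{equation}\label{Mexp}
M=\big(m_1\vartheta+m_2(\xi-\xi_*)^2\big)(1+o(1))\qquad\text{as }(t,\xi)\to(T_*,\xi_*).
\end{equation}
Set $\xi-\xi_*=(3m_1\vartheta/m_2)^{1/2}\zeta$ and integrate $\partial_\xi r=-M$. Locally uniformly in $\zeta$,
\[
r-r_*(t)=-c_1\vartheta^{3/2}\big(\zeta+\zeta^3+o(1)\big),\qquad
w-w(t,r_*(t))=c_2\vartheta^{1/2}\big(\zeta+o(1)\big),
\]
with $c_1,c_2>0$. This proves the convergence to $\overline W$. It also gives $[w]_{C^\nu}\ge c\,\vartheta^{-(3\nu-1)/2}$.

By \eqref{Mexp} and compactness, $M\ge c(\vartheta+(\xi-\xi_*)^2)$ in the whole wave zone for small $\vartheta$. So two characteristics whose labels differ by $s>0$ are at distance at least $c(\vartheta s+s^3)$. The values of $w$ on them differ by at most $Cs$. Therefore, for $1/3\le\nu\le1$,
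\[
[w]_{C^\nu}\le C\sup_{s>0}\frac{s}{(\vartheta s+s^3)^{\nu}}\le C\vartheta^{-(3\nu-1)/2}.
\]
In the wave zone, $\delta$ and $v$ are smooth functions of $(y,w,z,b)$ with nonzero $w$-derivative, and $z,b$ are uniformly Lipschitz in $r$. Behind the zone, $\delta$ and $\bv$ are uniformly Lipschitz. This proves (iii).
\end{proof}

\section{Closure of Bootstrap I}\label{sec3}

In this section we prove Proposition~\ref{prop1}. Norms are taken on the ball $\{r<\varrho(t)\}$, and $\|\cdot\|$ is the $L^2$ norm. Since $\varrho\ge1/2$, the Sobolev and Moser inequalities hold there with uniform constants.

\subsection{Estimate of the gravitational field}
The term $\mu t^{-2}\bh$ in \eqref{wave} is neither small nor of a favorable sign. The following lemma controls it.

\begin{lemma}\label{scaling}
Let $\bff=r^{-1}\varphi\,\omega$ be a smooth radial field that satisfies \eqref{bdry}, and let $\mathbf F=\mathcal L\bff$. Put $\bar S=\bar t\partial_t+r\partial_r$ and
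\[
\mathcal E=\frac1{2\bar t}\int_0^\varrho\Big((\bar S\varphi)^2+(\bar t^2-r^2)\varphi_r^2+\frac{2\bar t^2}{r^2}\varphi^2-\mu\varphi^2\Big)dr .
\]
Then
\begin{gather}
\int_0^\varrho\Big((\bar S\varphi)^2+(\bar t^2-r^2)\varphi_r^2+\frac{\bar t^2}{r^2}\varphi^2\Big)dr\le Ct\mathcal E,\label{coer}\\
\mathcal E(t)^{1/2}\le Ct_1^{1/2}\|V[\bff](t_1)\|+C\int_{t_1}^ts^{1/2}\|\mathbf F\|\,ds+C_\Lambda\ve\Big(\log\frac t{t_1}\Big)^{1/2},\label{Ebd}\\
\frac{\|\bff(t)\|}t+\int_{t_1}^t\frac{\|\bff\|}{s^2}\,ds\le C\|V[\bff](t_1)\|+C\int_{t_1}^t\|\mathbf F\|\,ds+C_\Lambda\ve t_1^{-1/2}.\label{base}
\end{gather}
\end{lemma}

\begin{proof}
Since $\varphi=O(r^2)$ at the center, integration by parts gives
\begin{multline*}
\int_0^\varrho\Big((\bar t^2-r^2)\varphi_r^2+\frac{2\bar t^2}{r^2}\varphi^2-6\varphi^2\Big)dr\\
=\int_0^\varrho(\bar t^2-r^2)\Big(\varphi_r-\frac{2\varphi}r\Big)^2dr+\frac{2(\bar t^2-\varrho^2)}{\varrho}\varphi(\varrho)^2\ge0 .
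\end{multline*}
As $\mu<6$, this proves \eqref{coer}.

Put $P=2r^{-2}-\mu\bar t^{-2}$. Then
\[
\varphi_{tt}-\varphi_{rr}+P\varphi=rF+O(t^{-3})\varphi .
\]
Because $\bar SP=-2P$, the product of the left side with $\bar S\varphi$ is $\partial_te_1-\partial_re_2$, where
\[
e_1=\frac{\bar t}2(\varphi_t^2+\varphi_r^2+P\varphi^2)+r\varphi_t\varphi_r,\qquad
e_2=\frac r2(\varphi_t^2+\varphi_r^2-P\varphi^2)+\bar t\varphi_t\varphi_r .
\]
Note that $\mathcal E=\int_0^\varrho e_1\,dr$ and that $e_2=0$ at $r=0$.

On $r=\varrho$, \eqref{bdry} gives $|\varphi|+|\partial\varphi|+t|\varphi_t+\varphi_r|\le C_\Lambda\ve$. We also have
\begin{align*}
e_1&=\tfrac14(\bar t+r)(\varphi_t+\varphi_r)^2+\tfrac14(\bar t-r)(\varphi_t-\varphi_r)^2+\tfrac12\bar tP\varphi^2,\\
e_1+e_2&=\tfrac12(\bar t+r)(\varphi_t+\varphi_r)^2+\tfrac12(\bar t-r)P\varphi^2 .
\end{align*}
So the boundary flux $(\varrho'-1)e_1+(e_1+e_2)$ is at most $C_\Lambda^2\ve^2/t$. Using \eqref{coer}, we obtain
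\[
\mathcal E'\le Ct^{1/2}\|\mathbf F\|\mathcal E^{1/2}+Ct^{-2}\mathcal E+C_\Lambda^2\ve^2/t .
\]
Moreover $\mathcal E(t_1)\le Ct_1\|V[\bff](t_1)\|^2$, because $|\nabla\bff|^2=f_r^2+2f^2/r^2$. Gronwall's inequality gives \eqref{Ebd}. Finally, \eqref{base} follows from $\|\bff\|\le C(t\mathcal E)^{1/2}$, \eqref{Ebd} and Fubini's theorem.
\end{proof}

\subsection{Pointwise decay}
Put $\|F\|_*=\|F\|_{H^3}+t\|F\|_{H^3(r<t/4)}$. Let $a$ denote any of the coefficients $(A^k)_k$, $\gamma-1$, $Q$.

\begin{lemma}\label{decay}
If $t^{1-\alpha}E$ is sufficiently small, then
\begin{gather}
\|\nabla V\|_*+t\|(V,\partial V)\|_{L^\infty}\le CE,\label{KS}\\
\|a\|_{H^4}+\|Sa\|_{H^3}+\|\nabla a\|_*+t\|(a,\partial a)\|_{L^\infty}\le Ct^{1-\alpha}E .\label{abd}
\end{gather}
For $O(3)$-equivariant tensor fields $F_1,F_2$ and $|I|+|I'|\le3$,
\begin{equation}\label{prod}
\|\partial_x^IF_1\,\partial_x^{I'}F_2\|\le Ct^{-1}\|F_1\|_*\|F_2\|_{H^3}.
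\end{equation}
\end{lemma}

\begin{proof}
If $F$ is equivariant, then $|\nabla^jF|$ is a radial function. The one-dimensional Sobolev inequality therefore gives
\begin{equation}\label{rad}
|\nabla^jF|\le Ct^{-1}\|F\|_{H^{j+1}}\qquad\text{for }r\ge t/4 .
\end{equation}
To prove \eqref{prod}, apply \eqref{rad} to the factor with fewer derivatives where $r\ge t/4$, and use the usual product estimate where $r<t/4$.

The bounds for $\|a\|_{H^4}$ and $\|Sa\|_{H^3}$ follow from Moser's inequality and $S\by=0$.

Let $\chi=\chi(\by)$ be a smooth cutoff, equal to $1$ for $y\le1/4$ and supported in $y\le1/2$. Put $\mathcal X=\|\chi\nabla V\|_{H^3}$, and let $\bff=\partial_x^I\bh$ with $|I|\le3$. Since $t\partial_t=S-x\cdot\nabla$,
\[
\|\chi\nabla\bff_t\|\le\tfrac12\|\chi\nabla^2\bff\|+CE/t,\qquad
\|\chi\bff_{tt}\|\le\tfrac14\|\chi\nabla^2\bff\|+CE/t .
\]
Two integrations by parts give $\|\chi\nabla^2\bff\|\le\|\chi\Delta\bff\|+CE/t$. By \eqref{wave} and the algebra property of $H^3$,
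\[
\|\chi(\bff_{tt}-\Delta\bff)\|\le Ct^{1-\alpha}E\,\mathcal X+CE/t .
\]
Summing over $I$, we get $\mathcal X\le Ct^{1-\alpha}E\,\mathcal X+CE/t$. Hence $\mathcal X\le CE/t$, which bounds $\|\nabla V\|_*$.

For $r\le t/4$, the pointwise bounds on $V$ and $\nabla V$ follow from
\[
\|\chi V\|_{W^{1,\infty}}\le C\|\nabla(\chi V)\|_{H^2}\le CE/t .
\]
For $r\ge t/4$ they follow from \eqref{rad}. The bound on $\partial_tV=(SV-x\cdot\nabla V)/t$ is a consequence. The rest of \eqref{abd} follows from
\[
\nabla a=t^{-1}\partial_{\by}a+t^{1-\alpha}\partial_\U a\,\nabla V,
\]
since $\partial_{\by}a$ vanishes at $\U=0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop1}}
We make the bootstrap assumption
\begin{equation}\label{boot1}
E\le2C_0E_1 .
\end{equation}
The constant $C_0$ is fixed below, and $c_0$ is then taken so small that Lemma~\ref{decay} applies and $2C_0c_0\le1$.

Apply $S+2$ to \eqref{wave}. This gives
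\[
\mathcal PS\bh=\mu t^{-2}S\bh-(SA^k)\partial_k\partial_t\bh+(S\gamma)\Delta\bh+(S+2)(t^{-1}QV).
\]
Let $\bff=\partial_x^IS^j\bh$ with $j\le1$ and $|I|+j\le4$. The terms of $\mathcal P\bff-\mu t^{-2}\bff$ that contain $Q$ are $O(t^{-\alpha}E^2)$ in $L^2$, by \eqref{abd} and the algebra property. Every other term has the form in \eqref{prod}, with $(F_1,F_2)$ equal to
\[
(\nabla a,\nabla V),\qquad(\nabla a,V[S\bh])\qquad\text{or}\qquad(\nabla V,Sa).
\]
Hence
\begin{equation}\label{source}
\|\mathcal P\bff-\mu t^{-2}\bff\|\le Ct^{-\alpha}E^2 .
\end{equation}
Since $\|a\|_{L^\infty}\le Ct^{-\alpha}E$, we also obtain $\|\mathcal LS^j\bh\|\le Ct^{-\alpha}E^2$ for $j=0,1$. Thus \eqref{base} applies to $\bh$ and $S\bh$ with this bound on the source.

Next multiply $\mathcal P\bff$ by $\bff_t$ and integrate over the ball. The energy density is $\frac12(|\bff_t|^2+\gamma|\nabla\bff|^2)$. The matrices $A^k$ are symmetric, so the terms with derivatives of the coefficients are at most $Ct^{-\alpha}E\|\partial\bff\|^2$.

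On the boundary we have $\varrho'=\lambda_+$, $\gamma=-\lambda_+\lambda_-$, $2\beta=\lambda_++\lambda_-$ and $\omega_kA^k=2\beta\,\omega\otimes\omega$. The flux density is therefore
\begin{multline*}
\frac{\lambda_+}2\big(|\bff_t|^2+\gamma|\nabla\bff|^2\big)+\gamma\,\bff_r\cdot\bff_t-\beta(\omega\cdot\bff_t)^2\\
=-\frac{\lambda_-}2|D_+\bff|^2+\frac{\lambda_+\gamma}2|\nabla^\perp\bff|^2+\beta|\bff_t^\perp|^2 .
\end{multline*}
By \eqref{bdry}, its integral over the sphere is at most $C\Lambda^2\ve^2t^{-2}$. With \eqref{source} we get
\[
\|\partial\bff(t)\|\le CE(t_1)+C\Lambda\ve t_1^{-1/2}+C\int_{t_1}^t\big(s^{-2}\|\bff\|+s^{-\alpha}E^2\big)ds .
\]
If $I\ne0$, then $\|\bff\|\le CE$. If $I=0$, the integral of $s^{-2}\|\bff\|$ is bounded by \eqref{base}.

The norm $E$ is equivalent to the sum of all the $\|\partial\bff\|$ and $t^{-1}(\|\bh\|+\|S\bh\|)$. The last term is also bounded by \eqref{base}. Therefore
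\[
E(t)\le CE_1+C\int_{t_1}^t\big(s^{-2}+s^{-\alpha}E\big)E\,ds .
\]
By \eqref{boot1}, $\int s^{-\alpha}E\,ds\le2C_0c_0\le1$. Gronwall's inequality gives $E\le C'E_1$, with $C'$ independent of $C_0$. The choice $C_0=\max(C',1)$ improves \eqref{boot1}. The pointwise bound follows from \eqref{KS}. \qed

\section{Closure of Bootstrap II}\label{sec4}

In this section we prove Proposition~\ref{prop2}.

\subsection{Equations in the wave zone}
Adding $\pm\Gamma$ times \eqref{EP1} to \eqref{EP2} gives
\[
t(D_\pm v\pm\Gamma D_\pm\ell)=-\alpha nv-\mu nb-\mu y(n-1+Kn\delta)\pm\Gamma\big(3\alpha(1-n)-2nv/y\big).
\]
By \eqref{hv}, $t\partial_rb=\delta-2b/y$ and $t\partial_tb$ are smooth functions of $(y,w,z,b)$ that vanish at $w=z=b=0$. Also $\partial_yJ$ is quadratic in $(v,b)$, and $\partial_bJ=O(v)$. So differentiating $J$ in $y$ and $b$ produces only quadratic terms.

To first order $v=w+z$, while $\ell=w-z$ and $3\alpha K=2-\alpha$. We obtain
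\begin{equation}\label{riem}
\begin{aligned}
tD_+w&=(1-\alpha-1/y)\,w+\mathcal R,\\
tD_-z&=(1/y-1)\,w+\mathcal R,\\
\lambda_+&=1+(1-K)\,w+\mathcal R,\\
t\partial_rb&=w+\mathcal R .
\end{aligned}
\end{equation}
Each $\mathcal R$ is a combination of $z$, $b$ and $w^2$ whose coefficients are smooth functions of $(y,w,z,b)$.

Now insert \eqref{scaled}, which says that $w=\sigma W/t$, $z=\sigma Z/t^2$ and $b=\sigma B/t^2$. We also have $y=1-q/t$. Let $f$ denote any smooth function of $(1/t,\sigma,q,W,Z,B)$, so that $\mathcal R=\sigma f/t^2$. Since
\[
D_-=D_++(\lambda_+-\lambda_-)M^{-1}\partial_\xi,\qquad Lq=t(1-\lambda_+),
\]
the system \eqref{riem} becomes
\begin{subequations}
\begin{align}
&LW=f/t,\label{S1}\\
&Lq=\sigma\big(-(1-K)W+f/t\big),\label{S2}\\
&\partial_\xi B=M(-W+f/t),\label{S3}\\
&\partial_\xi Z+t^{-1}Mf_0\,LZ=Mf/t,\qquad f_0=(\lambda_+-\lambda_-)^{-1}>0 .\label{S4}
\end{align}
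\end{subequations}
No negative power of $M$ occurs. This resembles the transversality argument of \cite{BKK}. On the front $\xi=q_0$ we have $W=Z=B=0$. Note that $0<\sigma\le1+\bar\tau$ and $L\sigma=(1-\alpha)\sigma$.

\subsection{Initial values}
Let $\varphi^0=rh^0$. For fixed $t_1$ and $\ve\to0$, the functions $(q,W,Z,B)$ converge in $C^\infty$ near $t=t_1$ to $(\xi,W^0,Z^0,B^0)$. By \eqref{hv} and \eqref{wz}, $B^0=\varphi^0/y$ and
\[
W^0=\frac1{2y}\Big(\varphi^0_r-\varphi^0_t+\frac{\varphi^0}t+\frac{\varphi^0}r\Big),\qquad
Z^0=\frac t{2y}\Big(-\varphi^0_r-\varphi^0_t+\frac{\varphi^0}t-\frac{\varphi^0}r\Big).
\]
By Lemma~\ref{linear}(a), these are smooth functions of $(q,1/t)$ up to $1/t=0$, where $W^0=-\Psi'$. For $Z^0$ we use that $\partial_t+\partial_r=-t^{-2}\partial_{1/t}$ at fixed $q$.

Consequently, if $t_1$ is large and $\ve\le\ve_0(t_1)$, then at $t=t_1$ all derivatives $L^k\partial_\xi^l(q,W,Z,B)$ with $k+l\le6$ are bounded independently of $t_1$. Moreover,
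\begin{equation}\label{init}
\|W(t_1)+\Psi'\|_{C^6}+\tau(t_1)\le C/t_1 .
\end{equation}

\subsection{Proof of Proposition~\ref{prop2}}
We make the bootstrap assumption
\begin{equation}\label{boot2}
|L^k\partial_\xi^l(q,W,Z,B)|\le N\qquad(k+l\le6).
\end{equation}
If $t_1$ is large in terms of $N$, then $(y,w,z,b)$ stays near $(1,0,0,0)$. The same derivatives of each $f$ are then $O_N(1)$. Below, $C_1$ denotes constants independent of $N$ and $t_1$.

\emph{Estimate of $W$.} By \eqref{S1}, $L^k\partial_\xi^lW=O_N(1/t)$ for $k\ge1$ and $k+l\le7$. Integrating with respect to $dt/t$ and using \eqref{init}, we get
\begin{equation}\label{West}
\partial_\xi^l(W+\Psi')=O_N(1/t_1)\qquad(l\le6).
\end{equation}

\emph{Estimate of $q$.} By \eqref{S2} and the bounds on $W$, for $k\ge1$ and $k+l\le7$,
\begin{equation}\label{Lq}
L^k\partial_\xi^lq=(1-K)(L^{k-1}\sigma)\Psi^{(l+1)}+O_N(\sigma/t_1).
\end{equation}
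Integrating the case $k=1$ and using $\sigma\,dt/t=d\tau$, we get
\begin{equation}\label{qest}
\partial_\xi^l\big(q-\xi-(1-K)\tau\Psi'\big)=O_N(1/t_1)\qquad(l\le6).
\end{equation}
Thus the derivatives of $q$ and $W$ in \eqref{boot2} are at most $C_1+O_N(1/t_1)$. So is $L^6M$, by \eqref{Lq}. This extra derivative prevents a loss in the next two estimates.

\emph{Estimate of $B$.} Derivatives that contain $\partial_\xi$ are obtained by differentiating \eqref{S3} at most five times. For $L^kB$ with $k\le6$, apply $L^k$ to \eqref{S3} and integrate from the front. All these derivatives are at most $C_1+O_N(1/t_1)$.

\emph{Estimate of $Z$.} Commuting \eqref{S4} with $L^k$, $k\le6$, gives
\[
(\partial_\xi+t^{-1}Mf_0L)\,L^kZ=O_N(1/t).
\]
Both $\xi$ and $t$ increase along the integral curves of this vector field. Traced backward, such a curve reaches the front or the slice $t=t_1$ within $\xi$-length $\xi_1-q_0$. Hence $|L^kZ|\le C_1+O_N(1/t_1)$. Derivatives of $Z$ that contain $\partial_\xi$ are $O_N(1/t)$, directly from \eqref{S4}.

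We now take $N=4C_1$ and then $t_1$ large. This improves \eqref{boot2} by a factor of two and closes the bootstrap. Dividing \eqref{S3} and \eqref{S4} by $M$ bounds $\partial_rB$ and $\partial_rZ$, which completes \eqref{p2a}. Estimates \eqref{p2b} and \eqref{p2c} are contained in \eqref{West}--\eqref{qest}. \qed

\section{Appendix}\label{app}

\subsection{Reduction of the Einstein equations}\label{reduction}
Let $R=t^\alpha r$ and $e=t^{-\alpha}\Gamma\partial_r$. Then $(u,e)$ is an orthonormal frame of the quotient by $SO(3)$, and
\[
e(R)=\Gamma,\qquad u(R)=\sqrt K(\alpha y+v),\qquad \nabla_uu=e(\log n)\,e .
\]
The Misner--Sharp mass is defined by $1-2m/R=\Gamma^2-u(R)^2$. By \eqref{vars},
\[
m=\tfrac16\bar\rho R^3\big(1+3(1+K)b/y\big).
\]
With indices in the quotient, put $\tilde G_{ab}=G_{ab}-g_{ab}G^c{}_c$. Every spherically symmetric metric satisfies
\[
\nabla_a\nabla_bR=\frac m{R^2}g_{ab}-\frac R2\tilde G_{ab},\qquad \nabla_am=\frac{R^2}2\tilde G_{ab}\nabla^bR .
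\]
The quotient components of \eqref{EE} are $\tilde G(u,u)=p$, $\tilde G(u,e)=0$ and $\tilde G(e,e)=\rho$. They imply the equations of \cite{MS}:
\begin{equation}\label{MSeq}
\begin{gathered}
e(m)=\tfrac12\rho R^2\Gamma,\qquad u(m)=-\tfrac12pR^2u(R),\\
u(u(R))=\Gamma e(\log n)-mR^{-2}-\tfrac12pR .
\end{gathered}
\end{equation}
Conversely, the third equation gives $\tilde G(u,u)=p$. Since $\Gamma>0$, the second and first then give the other two components.

Let $p_\perp$ be the tangential eigenvalue of $G$. The Bianchi identity gives
\[
e(p)+(\rho+p)e(\log n)=2\Gamma R^{-1}(p_\perp-p).
\]
The left side vanishes because $n=e^{-K\ell}$. So \eqref{MSeq} is equivalent to \eqref{EE}.

We have $3\alpha K=2-\alpha$ and $3\alpha^2(1+K)=2\mu$. Substitution then turns the first two equations of \eqref{MSeq} into \eqref{hv}, and the third into \eqref{EP2}. The divergence of the second identity in \eqref{hv} is \eqref{EP1}. The metric is smooth at the center, because $(\Gamma^2-1)/r^2$ is smooth there.

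The equation $\tilde G(u,e)=0$ shows that the radial expansion rate of $u$ is $e(u(R))/\Gamma$. Hence the radial expansion rate, the tangential expansion rate and the acceleration are
\begin{equation}\label{expansion}
\sqrt K\,t^{-\alpha}\Big(\frac\alpha t+v_r\Big),\qquad \sqrt K\,t^{-\alpha}\Big(\frac\alpha t+\frac vr\Big),\qquad -Kt^{-\alpha}\Gamma\ell_r .
\end{equation}

It remains to derive \eqref{wave}. Put $\boldsymbol\pi=t^{1-\alpha}(\bh_t-\bh/t)$, and regard $\bv$ as a function of $(\by,\boldsymbol\pi,\delta)$ through \eqref{hv}. Since $d\ell/d\delta=ne^{-\ell}$, we find
\[
\partial_{\boldsymbol\pi}\bv=-e^{-\ell},\qquad \partial_\delta\bv=-e^{-\ell}\bbeta,\qquad \partial_{\by}\bv=O(\delta^2).
\]
Multiplying \eqref{EP2} by $-e^\ell$ therefore gives
\[
D\boldsymbol\pi+\bbeta\,D\delta-n^2\Gamma^2\nabla\delta=t^{-1}\big(-\alpha\boldsymbol\pi+\mu\bb+O(|\U|^2)\big).
\]
The remainder is a smooth equivariant function of $(\by,\U)$. Next, $\partial_t\boldsymbol\pi+\alpha\boldsymbol\pi/t=t^{1-\alpha}\bh_{tt}$. For radial fields,
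\[
\partial_ih_j=\partial_jh_i,\qquad \nabla\dv\bh=\Delta\bh,\qquad \bbeta(\bbeta\cdot\nabla)\delta=\beta^2\nabla\delta .
\]
Dividing by $t^{1-\alpha}$ gives \eqref{wave}, with $A^k_{ij}=\beta_j\delta_{ik}+\beta_i\delta_{jk}$ and $\gamma=n^2\Gamma^2-\beta^2$.

\subsection{The linear equation}
Part (a) of the next lemma uses Friedlander's construction of the radiation field \cite{Fr}.

\begin{lemma}\label{linear}
Let $\bh^0$ solve \eqref{lin} with smooth radial data supported in $\{r\le R_0\}$, and let $\varphi^0=rh^0$.
\begin{enumerate}[(a)]
\item On each bounded $q$-interval, $\varphi^0$ is a smooth function of $(q,1/t)$ up to $1/t=0$.
\item For $\xi\ge1$ and $t\ge2\xi$,
\[
\|V[\bh^0]\|_{H^4(r<t-\xi)}+\|SV[\bh^0]\|_{H^3(r<t-\xi)}\le C\xi^{-1/2}.
\]
\item $\Psi'$ and $\Psi''$ tend to $0$ as $q\to\infty$. If $\bh^0\ne0$, then $\Upsilon_*>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) In the variables $q$ and $\varsigma=1/(t+r)$, equation \eqref{lin} reads
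\begin{equation}\label{goursat}
\partial_q\partial_\varsigma\varphi^0=\big(2(1-q\varsigma)^{-2}-\mu(1+q\varsigma)^{-2}\big)\varphi^0 .
\end{equation}
The coefficient is smooth on $[q_0,\xi_1]\times[0,\varsigma_0]$ for small $\varsigma_0$. The Goursat problem with data on $q=q_0$ and $\varsigma=\varsigma_0$ has a unique smooth solution on this closed rectangle. Since $1/t=2\varsigma/(1+q\varsigma)$, (a) follows.

(b) Each field $\bff=\Delta^iS^j\bh^0$ is a radial solution of \eqref{lin}. Lemma~\ref{scaling} with $\varrho=\bar t$ and $\Lambda=0$ gives $\mathcal E\le C$. For $r\le\bar t-\xi$ we have $\bar t^2-r^2\ge\xi\bar t$. Also $\bar t\varphi_t=\bar S\varphi-r\varphi_r$. So \eqref{coer} gives
\[
\|V[\bff]\|_{L^2(r<\bar t-\xi)}^2\le C/\xi .
\]
Interior estimates for $\Delta$ now yield (b).

(c) Letting $t\to\infty$ in (b) gives $\Psi'\in H^4(1,\infty)$. So $\Psi'$ and $\Psi''$ tend to $0$. Since $\Psi'(q_0)=0$, either $\Upsilon=-\Psi''$ has a positive maximum or $\Psi\equiv0$.

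Suppose that $\Psi\equiv0$, and take any point with $t$ large, $r>0$ and $q\ge q_0$. Then $\varphi^0$ solves \eqref{goursat} on $[q_0,q]\times[0,1/(t+r)]$, and it vanishes on the sides $q=q_0$ and $\varsigma=0$. By uniqueness it vanishes at the chosen point. Thus $\bh^0=0$ at late times, and hence at all times.
\end{proof}

\subsection{The nondegeneracy condition}\label{nondeg}
Let $\bff$ be radial and supported in $\{q\ge q_0\}$. The usual energy estimate and \eqref{base} give, for every $k$,
\begin{equation}\label{linen}
\|V[\bff](t)\|_{H^k}\le C_k\|V[\bff](1)\|_{H^k}+C_k\int_1^t\|\mathcal L\bff\|_{H^k}\,ds .
\end{equation}
Hence $\Psi'\in H^k$ depends continuously on the data, and the hypothesis of Theorem~\ref{thm2}(iii) is open.

To see that it can be satisfied, choose $q_1\in(q_0,1)$ and $\psi_0\in C_c^\infty(\R)$ such that $-\psi_0''$ has a single maximum point, which is nondegenerate. For large $\lambda$, put $\psi(q)=\lambda^{-2}\psi_0(\lambda(q-q_1))$. Let $\bh^0$ have the same data as $\tilde\bh=r^{-1}\psi(t-r)\,\omega$.

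We have $\mathcal L\tilde\bh=(2r^{-2}-\mu t^{-2})\tilde\bh$. So \eqref{linen}, applied to $\bh^0-\tilde\bh$, gives $\|\Psi'-\psi'\|_{H^k}\le C_k\|\psi\|_{H^k}$. After rescaling, this says that
\[
\Upsilon(q_1+\cdot/\lambda)=-\psi_0''+O(1/\lambda)\qquad\text{in }H^3(\R)\subset C^2(\R).
\]
The hypothesis therefore holds for large $\lambda$.

\end{document}
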